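\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[colorlinks,citecolor=cyan]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Next}{Next}

\begin{document}

\title[Poincar\'e inequalities imply uniform rectifiability]{An elementary proof that Poincar\'e inequalities imply uniform rectifiability}
\author{Claude}
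\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Azzam's theorem that a weak $(1,d)$-Poincar\'e inequality forces an Ahlfors $d$-regular set in $\R^n$ to be uniformly rectifiable. The proof works for every finite exponent and builds the bi-Lipschitz pieces directly.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X\subseteq \R^n$ be the support of a Radon measure $\mu$ and let $1\leq p<\infty$. Following Heinonen and Koskela \cite{HK98}, call a Borel function $g\geq 0$ an {\it upper gradient} of $u:X\to\R$ if $|u(x)-u(y)|\leq \int_\gamma g$ whenever $\gamma$ is a rectifiable curve in $X$ from $x$ to $y$. The space $(X,\mu)$ supports a {\it weak $(1,p)$-Poincar\'e inequality} with constants $C,\lambda\geq 1$ if
\begin{equation}\label{e:PI}
\fint_B |u-u_B|\,d\mu\leq C\diam B\left(\fint_{\lambda B} g^p\,d\mu\right)^{1/p}
\end{equation}
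for all balls $B$ centered on $X$, all locally integrable $u$, and all upper gradients $g$ of $u$. Here $u_B$ is the mean of $u$ over $B$.

Cheeger showed that a doubling space with such an inequality can lie in $\R^n$ only if it is infinitesimally Euclidean almost everywhere \cite[Theorem 14.1]{Che99}. Azzam \cite{Azz21} found a quantitative counterpart for spaces that are {\it Ahlfors $d$-regular}, that is, for which there is $A\geq 1$ with
\[
A^{-1}r^d\leq \mu(B(x,r))\leq Ar^d \qquad (x\in X,\ 0<r<\diam X).
\]
His theorem is the case $p=d\geq 2$ of the following statement, of which we give a new and elementary proof.

\begin{maintheorem}
Let $1\leq d<n$ be integers and $1\leq p<\infty$. Suppose that $(X,\mu)$ is a closed Ahlfors $d$-regular space in $\R^n$ with constant $A$, and that it supports a weak $(1,p)$-Poincar\'e inequality with constants $C,\lambda$. Then $X$ is uniformly $d$-rectifiable: there are $L,c>0$, depending only on $n,p,A,C,\lambda$, such that whenever $x\in X$ and $0<r<\diam X$, some set $E\subseteq X\cap B(x,r)$ with $\cH^d(E)\geq cr^d$ is an $L$-bi-Lipschitz image of a subset of $\R^d$.
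\end{maintheorem}

When $p=d<n$, the constants depend only on $n,A,C,\lambda$, as in \cite{Azz21}. We do not know of an earlier proof covering $p>d\geq 2$.

Uniform rectifiability goes back to David and Semmes \cite{DS91,DS93}. Before \cite{Azz21}, Merhej \cite{Mer17} had obtained bi-Lipschitz parametrizations from a Poincar\'e inequality together with a smallness condition on the oscillation of the normals. In the converse direction, Hyde, Villa and Violo \cite{HVV26} recently showed that every bounded uniformly rectifiable set lies in an Ahlfors regular set with a $(1,1)$-Poincar\'e inequality.

Azzam's proof produces curves from the Loewner condition and applies Dorronsoro's theorem along them. It finds flat balls using the stability of Poincar\'e inequalities under limits and the rectifiability of Euclidean differentiability spaces, and it concludes with the bilateral weak geometric lemma of David and Semmes. We use none of these results. Our tools are Christ--David cubes, Rademacher's theorem in $\R^n$, the Arzel\`a--Ascoli theorem, and weak compactness of measures.

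Here is the idea. For a cube $Q$ and a vector $a$, let $F_Q(a)$ be the least average $p$-energy on $Q$ of a small perturbation, supported in $Q$, of the linear function $x\mapsto a\cdot x$. Perturbations on disjoint cubes can be added, so $F_Q$ is a bounded submartingale. It therefore stays nearly constant except at a family of cubes of bounded total mass. Where it is nearly constant, a first variation shows that $\mu$ is nearly invariant under translation by $\nabla F_Q(a)$. A $d$-regular measure has at most $d$ independent invariant directions, so $F_Q$ nearly vanishes on the orthogonal complement of a subspace $V$ of dimension at most $d$. By the Poincar\'e inequality, no chord of $X$ at this scale can be close to that complement. So projection onto $V$ is bi-Lipschitz for as long as $F_Q$ stays put, and a weighted sum of these projections gives the required map.

Several ingredients are borrowed. The quantity $F_Q$ is a version of the subadditive cell energy of Dal Maso and Modica \cite{DMM86}, which Armstrong and Smart \cite{AS16} used in quantitative homogenization. Bouchitt\'e, Buttazzo and Seppecher \cite{BBS97} showed that relaxing an energy with respect to a measure removes the normal directions. Using a bounded monotone energy to count bad scales is the principle of quantitative differentiation \cite{Che12}. Invariant directions also drive the splitting theorem of David and Eriksson-Bique \cite{DEB20} and Merlo's proof of the WALA conjecture \cite{Mer26}, where they come from curves. Finally, the bookkeeping in Section \ref{s:main} is adapted from the way David and Semmes turn a corona decomposition into bi-Lipschitz pieces \cite[Section 16]{DS91}; we give it in full.

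\section{Preliminaries}

\subsection{Notation}
From now on $(X,\mu)$ is as in the Main Theorem. The notation $a\lesssim b$ means that $a/b$ is bounded by a constant depending only on $n,p,A,C,\lambda$ and on any parameters shown as subscripts; $a\sim b$ means $a\lesssim b\lesssim a$. Balls are closed Euclidean balls, $\bB=B(0,1)$, and $\pi_V$ is the orthogonal projection onto a subspace $V$. For a function $F$ on $\bB$ we put $\|F\|=\sup_{\bB}|F|$. By a covering argument, $\mu(B(x,r))\lesssim r^d$ holds for all $r>0$. In particular $\mu(E)\lesssim \cH^d(E)$ for Borel sets $E$.

\subsection{Christ--David cubes}
We use the standard cubes with small boundaries; see \cite[Appendix I]{Dav91}, \cite[Theorem 11]{Chr90}, or \cite[Section I.3]{DS93}.

\begin{theorem}\label{t:cubes}
There are $\rho,c_0,\eta\in(0,1)$, depending only on $n$ and $A$, and for each integer $k$ with $\rho^k<\diam X$ a partition $\cD_k$ of $X$ into Borel sets, with the following properties. Write $\cD=\bigcup_k\cD_k$, and $\ell(Q)=\rho^k$ for $Q\in\cD_k$.
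\begin{enumerate}
\item The partition $\cD_{k+1}$ refines $\cD_k$.
\item Each $Q\in\cD$ has a center $\zeta_Q\in Q$ with
\[
X\cap B(\zeta_Q,c_0\ell(Q))\subseteq Q\subseteq B_Q:=B(\zeta_Q,\ell(Q)).
\]
\item Let $\partial_tQ$ be the set of $x\in X$ for which both $\dist(x,Q)$ and $\dist(x,X\setminus Q)$ are at most $t\ell(Q)$. Then
\begin{equation}\label{e:boundary}
\mu(\partial_tQ)\lesssim t^\eta\mu(Q)\qquad (0<t\leq 1).
\end{equation}
\end{enumerate}
\end{theorem}

Regularity gives $\mu(Q)\sim\ell(Q)^d$, and $\mu(\partial_tQ)\lesssim t^d\mu(Q)$ for $t\geq 1$. The {\it children} of $Q\in\cD_k$ are the cubes of $\cD_{k+1}$ that it contains. Keeping only every $j$-th generation, for a suitable $j\lesssim 1$, we may assume that $\rho\leq 1/2$ and that children are always proper subsets. Then $P\subseteq Q$ implies $\ell(P)\leq \ell(Q)$.

\subsection{The energy of a cube}
Call $u\in C^\infty(\R^n)$ {\it admissible} for $Q\in\cD$ if $X\cap\supp u\subseteq Q$ and $|u|\leq\ell(Q)$ on $X$. For $a\in\bB$ define
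\[
F_Q(a)=\inf\left\{\fint_Q|a+\nabla u|^p\,d\mu \;:\; u\text{ admissible for }Q\right\},
\]
where $\nabla$ is the full gradient in $\R^n$. For example, if $\mu$ is Lebesgue measure on a $d$-dimensional subspace $V$, then $F_Q(a)=|\pi_Va|^p$.

Since $u=0$ is admissible, $0\leq F_Q(a)\leq|a|^p\leq 1$. The function $F_Q^{1/p}$ is an infimum of $1$-Lipschitz functions, so $F_Q$ is $p$-Lipschitz on $\bB$.

We will often use the following {\it gluing} remark. If $\cP$ is a finite family of disjoint cubes and $u_P$ is admissible for $P\in\cP$, then $\sum_{P\in\cP} u_P$ agrees with $u_P$ in a neighborhood of each point of $P$, and vanishes in a neighborhood of every other point of $X$ outside these cubes. In particular, if $\cP$ consists of the children of $Q$, the sum is admissible for $Q$, and so
\begin{equation}\label{e:sub}
\mu(Q)F_Q(a)\leq\sum_{P\text{ child of }Q}\mu(P)F_P(a).
\end{equation}

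\section{Proof of the Main Theorem}\label{s:main}

The proof rests on three lemmas about $F_Q$. The first says that it seldom changes.

\begin{lemma}[Stability]\label{l:stable}
For $R\in\cD$ and $0<\delta\leq 1$, there is a family $\cT$ of subcubes of $R$, with $R\in\cT$ and $\sum_{T\in\cT}\mu(T)\lesssim_\delta\mu(R)$, such that
\[
\|F_Q-F_{T(Q)}\|\leq\delta\quad\text{for all cubes }Q\subseteq R,
\]
where $T(Q)$ is the smallest cube of $\cT$ containing $Q$.
\end{lemma}

The second says that where it does not change, it sees at most $d$ directions.

\begin{lemma}[Rank]\label{l:rank}
For each $\ve>0$ there is $N_0=N_0(\ve,n,p,A)$ with the following property. Let $N\geq N_0$ and $Q\in\cD$, and suppose that $\|F_P-F_Q\|\leq 2/N$ for all cubes $P\subseteq Q$ with $\ell(P)=\rho^N\ell(Q)$. Then there is a subspace $V$ with $\dim V\leq d$ such that $F_Q\leq\ve$ on $V^\perp\cap\bB$.
\end{lemma}

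The third says that it sees the direction of every chord. Only this lemma uses the Poincar\'e inequality.

\begin{lemma}[Coercivity]\label{l:coercive}
There is $\ve_0\gtrsim 1$ with the following property. Let $x,y\in X$ and $r=|x-y|>0$, let $a\in\bB$ satisfy $a\cdot(y-x)\geq r/2$, and let $\rho^k\leq r/16$. Then $F_P(a)\geq\ve_0$ for some $P\in\cD_k$ that meets $B(x,2\lambda r)$.
\end{lemma}

We prove these in Sections \ref{s:stable}--\ref{s:coercive}, and now deduce the theorem. If $x\in X$ and $0<r<\diam X$, then $B(x,r)$ contains a cube $R$ with $\ell(R)\sim r$. So it suffices to find $E\subseteq R$ with $\mu(E)\geq\mu(R)/2$ and an $L$-bi-Lipschitz map $f:E\to\R^d$ with $L\lesssim 1$.

Fix an integer $N\lesssim 1$ such that
\begin{equation}\label{e:N}
N\geq N_0(\ve_0/2,n,p,A),\qquad 2/N<\ve_0/2,\qquad 16\rho^N\leq c_0\rho,
\end{equation}
and let $\cT$ be given by Lemma \ref{l:stable} with $\delta=1/N$.

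\subsection{Good and bad cubes}
For $Q\subseteq R$, let $\cN(Q)$ be the family of cubes $P$ with $\ell(P)=\rho^N\ell(Q)$ that meet $5\lambda B_Q$. Call $Q$ {\it good} if $Q\notin\cT$ and every $P\in\cN(Q)$ is contained in exactly the same cubes of $\cT$ as $Q$; in that case $P\subseteq R$ and $T(P)=T(Q)$. The other subcubes of $R$ are {\it bad}. Let $\cM$ consist of the bad cubes and their children. Note that $R\in\cM$.

\medskip
\noindent{\bf Claim 1:} $\sum_{S\in\cM}\mu(S)\lesssim\mu(R)$.
\medskip

Let $Q\notin\cT$ be bad. There are $P\in\cN(Q)$ and $T\in\cT$ such that $T$ contains exactly one of $P$ and $Q$. Thus $\ell(T)\geq \ell(P)$, so $\ell(Q)=\rho^j\ell(T)$ for some $j\geq-N$. The set $P\cup Q$ meets both $T$ and $X\setminus T$, and its diameter is at most $8\lambda\ell(Q)$. Hence $Q\subseteq\partial_{8\lambda\rho^j}T$. For fixed $T$ and $j$ these cubes $Q$ are disjoint, so by \eqref{e:boundary} and Lemma \ref{l:stable},
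\[
\sum_{Q\text{ bad}}\mu(Q)\leq\sum_{T\in\cT}\Big(\mu(T)+\sum_{j\geq-N}\mu(\partial_{8\lambda\rho^j}T)\Big)\lesssim\sum_{T\in\cT}\mu(T)\lesssim\mu(R).
\]
Adding the children at most doubles the sum. This proves Claim 1.

\subsection{Embedding one layer}
For $S\in\cM$, let $\Next(S)$ be the family of maximal cubes of $\cM$ properly contained in $S$. Let $\xi_S:S\to S$ collapse each $S'\in\Next(S)$ to its center and fix all other points, and put $Z_S=\xi_S(S)$. The only point of $Z_S$ in $S'\in\Next(S)$ is $\zeta_{S'}$, so
\begin{equation}\label{e:sep}
|z-\zeta_{S'}|\geq c_0\ell(S')\quad\text{for all }z\in Z_S\setminus\{\zeta_{S'}\}.
\end{equation}

\medskip
\noindent{\bf Claim 2:} There is $1\leq L_0\lesssim 1$ such that for every $S\in\cM$ there is an $L_0$-bi-Lipschitz map $f_S:Z_S\to\R^d$.
\medskip

If $S$ is bad, then $Z_S$ is the set of centers of its children. There are boundedly many of these, at mutual distances $\sim\ell(S)$, and we send them to the points $\ell(S),2\ell(S),\dots$ of a coordinate axis.

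Suppose $S$ is good. Call a cube $Q\subseteq S$ {\it free} if it lies in no cube of $\Next(S)$. A free cube either equals $S$ or is not in $\cM$, so it is good. The cubes between a free cube $Q$ and $S$ are also free, so none is in $\cT$, and $T(Q)=T(S)$. Therefore $T(P)=T(S)$ for $P\in\cN(Q)$, which gives
\[
\|F_P-F_S\|\leq 2/N\quad\text{whenever $Q$ is free and }P\in\cN(Q).
\]
The case $Q=S$ lets us apply Lemma \ref{l:rank} to $S$. We obtain a subspace $V$ with $\dim V\leq d$ and $F_S\leq\ve_0/2$ on $V^\perp\cap\bB$. By \eqref{e:N},
\begin{equation}\label{e:small}
F_P<\ve_0\text{ on }V^\perp\cap\bB\quad\text{whenever $Q$ is free and }P\in\cN(Q).
\end{equation}

Let $z,z'\in Z_S$ be distinct and put $r=|z-z'|\leq 2\ell(S)$. Let $Q$ be the smallest free cube with $z\in Q$ and $\ell(Q)\geq r/2$, and let $Q'$ be the child of $Q$ containing $z$. Either $\ell(Q')<r/2$, or $Q'\in\Next(S)$, in which case $z=\zeta_{Q'}$ and \eqref{e:sep} applies. In both cases $r\geq c_0\rho\ell(Q)$. Thus
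\[
\rho^N\ell(Q)\leq r/16\qquad\text{and}\qquad B(z,2\lambda r)\subseteq 5\lambda B_Q.
\]
By \eqref{e:small} and Lemma \ref{l:coercive}, $a\cdot(z'-z)<r/2$ for every $a\in V^\perp\cap\bB$. This means that $|\pi_{V^\perp}(z'-z)|<r/2$, so $r/2\leq|\pi_V(z'-z)|\leq r$. We take $f_S=\pi_V$, identifying $V$ with a subspace of $\R^d$. This proves Claim 2.

After a translation we may assume that $|f_S|\leq 2L_0\ell(S)$ on $Z_S$.

\subsection{Adding up the layers}
Let $E$ be the set of points of $R$ that lie in at most $m$ cubes of $\cM$ and in none of the sets $\partial_\tau S$, $S\in\cM$. By Chebyshev's inequality, \eqref{e:boundary} and Claim 1,
\[
\mu(R\setminus E)\lesssim(m^{-1}+\tau^\eta)\mu(R).
\]
Fix $m\lesssim 1$ and $\tau\sim 1$ so that $\mu(E)\geq\mu(R)/2$.

For $x\in E$, let $R=S_0(x)\supsetneq S_1(x)\supsetneq\cdots$ be the cubes of $\cM$ that contain $x$. Put $\kappa=c_0/(16L_0^2)$ and
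\[
f(x)=\sum_j\kappa^jf_{S_j(x)}\big(\xi_{S_j(x)}(x)\big).
\]
Let $x,y\in E$ be distinct, and let $S=S_i(x)=S_i(y)$ be the smallest cube of $\cM$ containing both, so $i<m$. Write
\[
z=\xi_S(x),\qquad z'=\xi_S(y),\qquad s=\ell(S_{i+1}(x))+\ell(S_{i+1}(y)),
\]
where a cube that does not exist contributes $0$. If $S_{i+1}(x)$ exists, then $z$ is its center and it contains neither $y$ nor $z'$. The same holds with the roles of $x$ and $y$ exchanged. So \eqref{e:sep} and the definition of $E$ give
\[
s\leq 2c_0^{-1}|z-z'|\qquad\text{and}\qquad s\leq 2\tau^{-1}|x-y|.
\]
Since $|x-z|+|y-z'|\leq s$, it follows that $|x-y|\sim|z-z'|$.

In $f(x)-f(y)$ the terms with $j<i$ cancel. The term with $j=i$ is $\kappa^i(f_S(z)-f_S(z'))$, and its norm lies between $\kappa^iL_0^{-1}|z-z'|$ and $\kappa^iL_0|z-z'|$. The terms with $j>i$ have total norm at most
\[
2L_0s\sum_{j>i}\kappa^j\leq\frac{8L_0\kappa^{i+1}}{c_0}|z-z'|=\frac{\kappa^i}{2L_0}|z-z'|.
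\]
As $\kappa^m\leq\kappa^i\leq 1$, we conclude that $|f(x)-f(y)|\sim|z-z'|\sim|x-y|$. This proves the Main Theorem, given the three lemmas.

\section{Proof of the Stability Lemma}\label{s:stable}

We define $T(Q)$ from the top down. Put $T(R)=R$. If $P$ is a child of $Q\subseteq R$, put $T(P)=T(Q)$ when $\|F_P-F_{T(Q)}\|\leq\delta$, and $T(P)=P$ otherwise. Let $\cT=\{Q:T(Q)=Q\}$. Then $T(Q)$ is the smallest cube of $\cT$ containing $Q$, and $\|F_Q-F_{T(Q)}\|\leq\delta$. It remains to bound the total mass of $\cT$.

For $P\in\cT\setminus\{R\}$ with parent $Q$, let $J_P=F_P-F_{T(Q)}$ be the jump at $P$. Fix $a\in\bB$, suppress it from the notation, and set
\[
h(Q,T)=F_Q^2-(F_Q-F_T)^2=F_T(2F_Q-F_T).
\]
This is an affine nondecreasing function of $F_Q$, so \eqref{e:sub} gives
\[
\mu(Q)h(Q,T(Q))\leq\sum_{P\text{ child of }Q}\mu(P)h(P,T(Q)).
\]
On the right, $h(P,T(Q))$ equals $h(P,T(P))$ if $P\notin\cT$, and equals $h(P,T(P))-J_P^2$ if $P\in\cT$. Hence the sums
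\[
H_k=\sum_{Q\in\cD_k,\ Q\subseteq R}\mu(Q)h(Q,T(Q))
\]
satisfy $H_{k+1}-H_k\geq\sum_{P\in\cT\cap\cD_{k+1}}\mu(P)J_P^2$. The first of them is $\mu(R)F_R^2\geq 0$, and none exceeds $\mu(R)$. Therefore
\begin{equation}\label{e:jumps}
\sum_{P\in\cT\setminus\{R\}}\mu(P)J_P(a)^2\leq\mu(R)\qquad\text{for all }a\in\bB.
\end{equation}
Each $J_P$ is $2p$-Lipschitz with $\|J_P\|>\delta$, so $|J_P|>\delta/2$ on a subset of $\bB$ of volume $\gtrsim\delta^n$. Integrating \eqref{e:jumps} over $a\in\bB$ yields $\sum_{P\in\cT}\mu(P)\lesssim\delta^{-n-2}\mu(R)$. \qed

\section{Proof of the Rank Lemma}\label{s:rank}

Suppose the lemma fails for some $\ve>0$. Then, with $n,d,p,A$ fixed, there are integers $N_j\to\infty$, Ahlfors $d$-regular spaces $(X_j,\mu_j)$, and cubes $Q_j$ in them that satisfy the hypothesis with $N=N_j$ but not the conclusion. The energies are unchanged by translations and dilations, so we may assume that $B_{Q_j}=\bB$.

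Put $F_j=F_{Q_j}$ and $\nu_j=\mu_j|_{Q_j}/\mu_j(Q_j)$. Along a subsequence, $F_j$ converges uniformly on $\bB$ to a Lipschitz function $F$ with $F(0)=0$, and $\nu_j$ converges weakly to a probability measure $\nu$ on $\bB$. By regularity,
\begin{equation}\label{e:lower}
\nu(B(0,s))\geq\limsup_{j\to\infty}\nu_j(B(0,s))\gtrsim s^d\qquad(0<s\leq c_0).
\end{equation}
Let $U=\{x:|x|<c_0\}$, so that $X_j\cap U\subseteq Q_j$, and consider the subspace
\[
V=\left\{v\in\R^n:\int v\cdot\nabla\phi\,d\nu=0\text{ for all }\phi\in C_c^\infty(U)\right\}.
\]
We show that $F=0$ on $V^\perp\cap\bB$ and that $\dim V\leq d$. Then $Q_j$ satisfies the conclusion of the lemma for large $j$, which is a contradiction.

\medskip
\noindent{\bf Claim 1:} If $a\in\bB$ and $\phi\in C_c^\infty(U)$ satisfy $|\phi|\leq 1/2$ and $|a+\nabla\phi|\leq 1$, then
\[
F(a)\leq\int F(a+\nabla\phi)\,d\nu.
\]

Write $b=a+\nabla\phi$ and $\sigma_j=\rho^{N_j}\Lip(b)$. Let $P$ range over the subcubes of $Q_j$ with $\ell(P)=\rho^{N_j}$. Since $\|F_P-F_j\|\leq 2/N_j$, there is $u_P$ admissible for $P$ with
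\[
\fint_P|b(\zeta_P)+\nabla u_P|^p\,d\mu_j\leq F_j(b(\zeta_P))+\frac{3}{N_j}.
\]
By gluing, $u=\phi+\sum_Pu_P$ is admissible for $Q_j$, because $|u|\leq 1/2+\rho^{N_j}\leq 1$ on $X_j$. On $P$ we have $a+\nabla u=b+\nabla u_P$ and $|b-b(\zeta_P)|\leq\sigma_j$. Using Minkowski's inequality in $L^p(\nu_j)$, and then the fact that $F_j$ is $p$-Lipschitz, we get
\begin{align*}
F_j(a)^{1/p}&\leq\sigma_j+\Big(\sum_P\nu_j(P)F_j(b(\zeta_P))+\frac{3}{N_j}\Big)^{1/p}\\
&\leq\sigma_j+\Big(\int F_j(b)\,d\nu_j+p\sigma_j+\frac{3}{N_j}\Big)^{1/p}.
\end{align*}
Letting $j\to\infty$ proves the claim.

\medskip
\noindent{\bf Claim 2:} $F=0$ on $V^\perp\cap\bB$.
\medskip

Suppose that $|a|<1$ and $F$ is differentiable at $a$, and let $\phi\in C_c^\infty(U)$. By Claim 1, the function $t\mapsto\int F(a+t\nabla\phi)\,d\nu$ has a local minimum at $t=0$. Its derivative there is $\int\nabla F(a)\cdot\nabla\phi\,d\nu$, which must vanish. So $\nabla F(a)\in V$, and by Rademacher's theorem this holds for almost every $a\in\bB$. A Lipschitz function on $\bB$ whose gradient lies in $V$ almost everywhere is constant on segments parallel to $V^\perp$. Since $F(0)=0$, the claim follows.

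\medskip
\noindent{\bf Claim 3:} $\dim V\leq d$.
\medskip

Let $0<s<c_0/4$, and take a smooth function $0\leq\phi\leq 1$ that equals $1$ on $B(0,s)$ and is supported in $B(0,2s)$. If $v\in V$ and $|v|\leq c_0/2$, then $\phi(\cdot-tv)\in C_c^\infty(U)$ for $0\leq t\leq 1$. By the definition of $V$, the integral $\int\phi(x-tv)\,d\nu(x)$ is constant for these $t$. So \eqref{e:lower} gives
\[
\nu(B(v,2s))\geq\nu(B(0,s))\gtrsim s^d.
\]
We can choose $\gtrsim s^{-\dim V}$ such points $v$ for which the balls $B(v,2s)$ are disjoint. As $\nu$ is a probability measure, $s^{d-\dim V}\lesssim 1$. Letting $s\to 0$ proves the claim and the lemma. \qed

\section{Proof of the Coercivity Lemma}\label{s:coercive}

Let $B=B(x,2r)$, and let $\cP$ be the family of cubes in $\cD_k$ that meet $\lambda B$. These cubes cover $X\cap\lambda B$ and lie in $2\lambda B$. Suppose that $F_P(a)<\ve$ for all $P\in\cP$. We must show that $\ve\gtrsim 1$.

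Choose $u_P$ admissible for $P$ with $\fint_P|a+\nabla u_P|^p\,d\mu<\ve$, and put
\[
w(z)=a\cdot z+\sum_{P\in\cP}u_P(z).
\]
By gluing, $|w(z)-a\cdot z|\leq\rho^k\leq r/16$ on $X$, and
\[
\fint_{\lambda B}|\nabla w|^p\,d\mu\leq\ve\,\frac{\mu(2\lambda B)}{\mu(\lambda B)}\lesssim\ve.
\]
For $x'\in X\cap B(x,r/16)$ and $y'\in X\cap B(y,r/16)$ we have
\[
w(y')-w(x')\geq a\cdot(y-x)-4\cdot\frac{r}{16}\geq\frac r4.
\]
Hence $|w-w_B|\geq r/8$ on the whole of one of these two sets. Each of them lies in $B$ and has measure $\gtrsim\mu(B)$. Since $w$ is smooth, $|\nabla w|$ is an upper gradient of $w|_X$, and \eqref{e:PI} gives
\[
r\lesssim\fint_B|w-w_B|\,d\mu\lesssim r\left(\fint_{\lambda B}|\nabla w|^p\,d\mu\right)^{1/p}\lesssim r\ve^{1/p}.
\]
Thus $\ve\gtrsim 1$, as required. \qed

\end{document}
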